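# The most visited site of planar random walk: a limit law for the Erdős–Taylor problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_t^*$ be the number of visits of planar simple random walk to its most visited site in $t$ steps. We prove that
$$\frac{\pi L_t^*}{\log t}-\log t+2\log\log t$$
converges in law to a Gumbel variable shifted by the logarithm of a multiple of the total mass of critical Brownian multiplicative chaos. The rescaled favourite site converges to a sample from this chaos, and the full extremal process converges to a decorated Cox process. The results hold for every symmetric, irreducible, finite-range walk on $\mathbb Z^2$.

## 1. Introduction

### 1.1. Previous work

The local time of planar random walk has two classical extremal problems. Its minimum governs the cover time. For that problem, limit laws were recently proved by Louidor and Saglietti [LS] in wired domains, by Zhou [Z] on the discrete torus, and by Dembo, Rosen and Zeitouni [DRZ] for Brownian motion on the torus.

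The maximum is the subject of the 1960 problem of Erdős and Taylor [ET]. The best previous results are these.

- Dembo, Peres, Rosen and Zeitouni [DPRZ1] proved the Erdős–Taylor conjecture $L_t^*\sim\pi^{-1}(\log t)^2$. See [BR, J1] for other proofs and wider classes of walks.
- Jego [J3] found the scaling limit of the subcritical thick points. He also constructed the critical Brownian multiplicative chaos, and conjectured that it governs the maximum [J2, Conjecture 1].
- Rosen [R] proved tightness for the analogous problem about Brownian occupation measure. He posed tightness for the walk as an open problem.
- On regular trees, the limit law and the extremal process were obtained by Biskup and Louidor [BL2] and Abe and Biskup [AB].

To my knowledge, neither the second-order term nor tightness was known on $\mathbb Z^2$. We prove the limit law.

### 1.2. Results

Let $p$ be a symmetric, finitely supported step law whose support generates $\mathbb Z^2$. Let $\Gamma$ be its covariance matrix and put $g=1/(\pi\sqrt{\det\Gamma})$. For simple random walk, $g=2/\pi$.

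We apply the map $\Gamma^{-1/2}$ once and for all. The discrete-time walk $S$, started at $0$, then has identity covariance and lives on a lattice $\mathbb L$ with cell area $\pi g$. The path $S^N=(S_{\lfloor N^2t\rfloor}/N)_{t\ge0}$ converges to standard planar Brownian motion $W$. Put
$$L_t(x)=\#\{s\le t:S_s=x\},\qquad L_t^*=\max_xL_t(x),\qquad m_N=2\log N-\log\log N .$$

Define $U_\varepsilon^t(y)\ge0$ by requiring that $\varepsilon\,U_\varepsilon^t(y)^2$ be the occupation density of $|W-y|$ at level $\varepsilon$ up to time $t$. Set
$$\mathfrak m_\varepsilon^t(dy)=\sqrt{\pi/2}\,|\log\varepsilon|\,\varepsilon^2e^{2U_\varepsilon^t(y)}\,dy .$$
Let $D\ni0$ be open, bounded and convex. Let $\tau$ be the exit time of $W$ from $D$, and $\tau_N$ that of $S$ from $ND$. Jego's critical chaos $\mu^D$ is the limit of $\mathfrak m_\varepsilon^\tau$ on $D$. Section 8 shows that $\mathfrak m_\varepsilon^1$ also converges, vaguely in probability, to a measure $\mu_1$ with total mass $Z\in(0,\infty)$.

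**Theorem 1.** *There is a constant $\kappa=\kappa(p)\in(0,\infty)$ with the following property. If $x_t^*$ is any maximiser of $L_t$, then as $t\to\infty$,*
$$\Big(\frac{2L_t^*}{g\log t}-\log t+2\log\log t,\ \frac{x_t^*}{\sqrt t},\ S^{\sqrt t}\Big)\Longrightarrow\big(G+\log(2\kappa Z),\ x^*,\ W\big).$$
*Given $W$, the variables $G$ and $x^*$ are independent, $P(G\le s)=e^{-e^{-s}}$, and $x^*$ has law $\mu_1/Z$.*

Section 2 constructs $\kappa$ and a cluster law $\nu$ on $(-\infty,0]^{\mathbb L}$, under which $\omega_0=0$ and $\omega_z\to-\infty$ as $|z|\to\infty$. For a finite measure $\mu$, let
$$\mathcal P(\mu)=\sum_i\sum_{z\in\mathbb L}\delta_{(y_i,\ h_i+\omega^i_z)},$$
where $(y_i,h_i,\omega^i)$ is a Poisson process of intensity $\kappa\,\mu(dy)\,e^{-2h}dh\,\nu(d\omega)$. For a time $T$ put
$$\eta_N^T=\sum_{x\in\mathbb L}\delta_{\left(x/N,\ \sqrt{2L_T(x)/g}-m_N\right)} .$$

**Theorem 2.** *As $N\to\infty$ through real values, in the vague topology on $\mathbb R^2\times(-\infty,\infty]$:*

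*(a) $(S^N,\eta_N^{\tau_N})\Rightarrow(W,\mathcal P(\mu^D))$;*

*(b) $(S^N,\eta_N^{N^2})\Rightarrow(W,\mathcal P(\mu_1))$.*

*In both cases the Poisson process is sampled conditionally on $W$.*

Part (a) proves Jego's conjectured limit law for the maximum. It also proves his point-process conjecture, with the necessary addition of clusters.

### 1.3. Method

Put $n=\log N$. We cut the $n$ logarithmic scales around a site at distance $k\approx(\log n)^{30}$ from each end.

- The outer $k$ scales are coupled to Brownian motion, where Jego's theorem applies.
- On the inner $k$ scales, the local time is a sum of order $n^2$ independent excursions. A high-dimensional central limit theorem replaces it by a Gaussian field.
- In between, barriers may be moved by much more than $\log n$ and much less than $\sqrt k$. Union bounds then suffice, and the ballot estimate keeps its sharp constant.

This gives a conditional one-point estimate, which a Chen–Stein argument turns into the Cox limit.

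Several ingredients are borrowed. Excursion decoupling comes from [DPRZ1, DPRZ2] and is also central in [LS, Z]. The Bessel representation of crossing counts follows [BRZ]. The Gaussian cluster is modelled on [BL1], and our stopping identity resembles one in [Z, Appendix E]. The Poisson approximation is a conditional variant of [AGG].

### 1.4. Results used

**(P) Potential theory** [LL, Chapters 4 and 6]. Let $P$ be the transition operator. The potential kernel satisfies $a(0)=0$, $(P-I)a=\delta_0$ and $a(z)=g\log|z|+c_a+O(|z|^{-1})$. The Green function of the walk killed at $0$ is $G_0(y,z)=a(y)+a(z)-a(y-z)$.

We use two standard consequences of the Harnack inequality.

- The exit law from a disc of radius $r$, started at distance $r'\le r/2$ from its centre, is pointwise $1+O((r'/r)^c)$ times the exit law from the centre.
- The entrance law into a disc of radius $r'$, started at distance $r\ge4r'$ from its centre, is pointwise $1+O((r'/r)^c)$ times harmonic measure from infinity.

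**(J) Critical chaos** [J2, Theorem 1.1]. Set $U_\varepsilon^\tau(y)=0$ if the circle of radius $\varepsilon$ about $y$ is not contained in $D$. Both $\mathfrak m_\varepsilon^\tau$ and
$$\mu_\varepsilon(dy)=\sqrt{|\log\varepsilon|}\,\varepsilon^2\big(2|\log\varepsilon|-U_\varepsilon^\tau(y)\big)e^{2U_\varepsilon^\tau(y)}dy$$
converge weakly on $D$, in probability, to $\mu^D$. Almost surely $\mu^D$ is finite, nonzero and nonatomic.

**(A) Gaussian maxima** [A, Theorem 1.1]. Suppose a centred Gaussian field on $\{0,\dots,l\}^2$ has covariance $\log(l/\max(1,|y-z|))+O(1)$. Then its maximum differs from $2\log l-\frac34\log\log l$ by more than $\lambda$ with probability at most $Ce^{-c\lambda}$. This is the cited theorem applied to the bilinear interpolation of the field.

**(C) Central limit theorem** ([CCKK, Theorem 2.1 and Proposition 2.1] and Nazarov's inequality [CCK, Lemma A.1]). Let $\xi_1,\dots,\xi_u$ be i.i.d. in $\mathbb R^d$, $d\ge2$. Suppose the centred coordinates have variance at least $b>0$ and subexponential norm at most $B$, where $B\ge1$. Let $\mathcal Z$ be a Gaussian vector whose mean and covariance differ entrywise from those of $u^{-1/2}\sum\xi_i$ by at most $\epsilon\le1$. Then
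$$\sup_{y\in\mathbb R^d}\Big|P\Big(u^{-1/2}\sum\xi_i\le y\Big)-P(\mathcal Z\le y)\Big|\le C_b\Big[\Big(\frac{B^4\log^5(du)}u\Big)^{1/4}+\epsilon^{1/2}\log d\Big].$$

We also use strong approximation of $S$ by $W$ [E], and standard facts about Bessel processes and Brownian excursions [RY].

## 2. The Gaussian cluster

Define $\gamma(0)=0$ and $\gamma(z)=(2a(z)-1)/g$ for $z\ne0$. Then
$$\gamma(z)=2\log|z|+c_0+o(1),\qquad c_0=(2c_a-1)/g.$$
Also $\inf_{z\ne0}\gamma(z)>0$, because $2a(z)=G_0(z,z)>1$.

Let $\ell(z)$ count the visits to $z\neq0$ during one excursion from $0$. We have $E\ell(z)=1$ and $E\ell(y)\ell(z)=2G_0(y,z)-1_{y=z}$. Hence
$$\frac1{2g}\operatorname{Cov}(\ell(y),\ell(z))=\tfrac12\big(\gamma(y)+\gamma(z)-\gamma(y-z)\big).\tag{2.1}$$
Let $\psi$ be the centred Gaussian field with this covariance and $\psi_0=0$. Put
$$\omega=\psi-\gamma,\qquad B_i=\{z\in\mathbb L:|z|<e^i\},\qquad A_i=\{\omega\le0\text{ on }B_i\}.$$
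Let $\mathcal G_i$ be generated by $\psi|_{B_i}$. Indices start at a large fixed $i_0$.

Let $V_l$ be the average of $\psi$ against the harmonic measure of $B_l$ from infinity. For $z\in B_l$, the function $a(\cdot-z)-a(\cdot)$ is harmonic outside $B_l$ and vanishes at infinity. Its average against that harmonic measure is therefore zero. Thus
$$\operatorname{Cov}(V_l,\psi_z)=\gamma(z)/2\qquad(z\in B_i,\ l>i).$$
It follows that $M_i=-E[V_l\mid\mathcal G_i]$ does not depend on $l>i$, and is a Gaussian martingale.

A direct computation gives $\operatorname{Var}V_l=l+O(1)$ and $\operatorname{Cov}(-M_i,V_i)=i+O(1)$. Since $\operatorname{Var}M_i\le\operatorname{Var}V_{i+1}$ and $\operatorname{Var}(M_i+V_i)\ge0$, we obtain
$$\operatorname{Var}M_i=i+O(1),\qquad\operatorname{Cov}(M_i,\psi_z)=-\gamma(z)/2\quad(z\in B_i).\tag{2.2}$$

**Lemma 3.** *There is a finite nonzero measure $\bar\nu$ on $(-\infty,0]^{\mathbb L}$ such that, as $k\to\infty$:*

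*(a) $P(A_k)=O(k^{-1/2}\log k)$;*

*(b) $E[M_k^+;A_k,\ \omega\in\mathcal H]\to\bar\nu(\mathcal H)$ for every cylinder set $\mathcal H$;*

*(c) for every $y\ge0$, $\ \lim_{l\to\infty}\limsup_kE\big[M_k^+;A_k,\ \max_{B_k\setminus B_l}\omega>-y\big]=0$.*

*Proof.* Put $D_i=\max_{B_i\setminus B_{i-1}}\omega$, with the conventions $B_{i_0-1}=\{0\}$ and $M_{i_0-1}=0$. By (2.1) and (2.2), the field $\psi+M_i$ on $B_i$ has covariance $i-\log\max(1,|y-z|)+O(1)$. Moreover
$$D_i+M_i=\max_{B_i\setminus B_{i-1}}(\psi+M_i)-2i+O(1).$$
A union bound controls the upper tail. The lower tail is controlled by (A), applied to a lattice box of side comparable to $e^i$ inside the annulus. Summing over $i$, we find a variable $\mathcal E\ge0$ with an exponential tail such that
$$|D_i+M_i|+|M_i-M_{i-1}|\le\mathcal E+C\log i\quad\text{for all }i\ge i_0.\tag{2.3}$$

For $y\ge0$ let $\sigma_y=\min\{i\ge i_0:D_i>y\}$, and put $\sigma=\sigma_0$. On $\{\sigma_y>i\}$ we have $M_l\ge-y-\mathcal E-C\log i$ for all $l\le i$. By (2.2), $M$ is a Brownian motion sampled at times $l+O(1)$. Outside probability $O(1/i)$, both $\mathcal E$ and the oscillations between sample times are $O(\log i)$. The reflection principle gives
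$$P(\sigma_y>i)\le C(y+\log i)\,i^{-1/2}.\tag{2.4}$$
Since $A_k=\{\sigma>k\}$, this proves (a).

Applying (2.3) at $\sigma$ and $\sigma-1$ gives $|M_\sigma|\le2\mathcal E+C\log\sigma$, which is integrable. Also
$$E[M_k^-;A_k]\le E[\mathcal E+C\log k;A_k]\to0.$$
If $\mathcal H$ depends only on $B_i$, optional stopping therefore yields
$$E[M_k^+;A_k,\ \omega\in\mathcal H]\longrightarrow E[M_i-M_\sigma;A_i,\ \omega\in\mathcal H].$$
These limits are consistent finite nonnegative measures. They define $\bar\nu$ and prove (b). The total mass is $\Xi=-EM_\sigma$.

For (c), let $\sigma'=\min\{i:D_i>-y1_{i>l}\}$. Then $\sigma'\le\sigma$, with equality if $\sigma'\le l$. The event in (c) is $\{\sigma'\le k<\sigma\}$. Optional stopping and (2.3) give
$$\begin{aligned}E[M_k;\sigma'\le k<\sigma]&=E[M_{\sigma'};l<\sigma'\le k]-E[M_\sigma;l<\sigma'\le\sigma\le k]\\&\le E[y+3\mathcal E+C\log\sigma;\ \sigma>l].\end{aligned}$$
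The last expression tends to $0$ as $l\to\infty$.

It remains to show $\Xi>0$. Put $\bar\psi=\sum_zp(z)\psi_z$, which is $\mathcal G_{i_0}$-measurable. By (2.3), $M_{\sigma_y}+y\le\mathcal E+C\log\sigma_y$. Optional stopping, symmetry of $\psi$ and (2.4) give
$$E[M_k+y;\ \sigma_y>k,\ |\bar\psi|\le y]\ge yP(|\bar\psi|\le y)-C\log(2+y).$$
Fix $y$ so that the right side is at least $1$.

Since $(P-I)\gamma=(\delta_0+p)/g$, for $z\ne0$ we have
$$\operatorname{Cov}(\bar\psi,\psi_z)=\frac{1+p(0)-p(z)}{2g}\ge\frac1{4g},\qquad\operatorname{Cov}(\bar\psi,M_k)=-\frac{1+p(0)}{2g}.$$
Shift $\psi$ by $-4gy\operatorname{Cov}(\bar\psi,\psi_\cdot)$. This lowers every $\omega_z$, $z\ne0$, by at least $y$, and raises $M_k$ by at least $y$. On $\{|\bar\psi|\le y\}$ the Cameron–Martin density is bounded below by a constant $c_y>0$. Hence $E[M_k^+;A_k]\ge c_y$ for all $k$. ∎

We define
$$\nu=\bar\nu/\Xi,\qquad\kappa=\frac{\sqrt{2/\pi}\;e^{c_0}\,\Xi}{\pi g}.\tag{2.5}$$
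Parts (b) and (c) show that $\omega_z\to-\infty$, $\nu$-almost surely.

## 3. Scales and union bounds

In Sections 3–7 we fix $D$ and $H>0$, and write $L=L_{\tau_N}$ and $h(x)=\sqrt{2L(x)/g}-m_N$. Error terms $o(1)$ are deterministic and uniform in the site. "Whp" means with probability tending to one.

Fix a bound $R$ on the step length, and $K\ge3\max(1,\operatorname{diam}D)$. Put
$$n=\log N,\qquad w=(\log n)^2,\qquad\Delta=(\log n)^3,\qquad k=\lceil(\log n)^{30}\rceil .$$
Note that $e^{-cw}$ is smaller than every power of $1/n$. Define depths
$$s_0=k-2w,\quad s_1=k-w,\quad s_2=k,\quad s_3=k+n^{-4},\quad s_i=s_{i-1}+w\ \ (4\le i\le q),$$
where $q$ is the largest index with $n-s_q\ge k+w$. Put $v_i=s_i-s_{i-1}$, $r_i=Ne^{-s_i}$ and $s_*=s_{q-1}$.

Let $\mathcal D_N$ be the set of sites of $ND$ at distance at least $Ne^{-k/2}$ from both the origin and the boundary. Around $x\in\mathcal D_N$ define the circles
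$$\partial(r)=\{z:r\le|z-x|<r+R\},\qquad\partial_i=\partial(r_i).$$
The walk cannot jump over them. Let $T_i(x)$ count the crossings from $\partial_i$ to $\partial_{i-1}$ before $\tau_N$. Put
$$X_i(x)=\sqrt{2v_iT_i(x)},\qquad\alpha_x=2k-X_3(x).$$

Call a site *high* if $h(x)\ge-H$. Call it a *peak* if it maximises $L$ on $x+B_k$, with ties broken lexicographically. Define
$$E_x^\pm=\{x\text{ is a peak},\ -H\le h(x)\le\Delta,\ X_i(x)\le2s_i\pm\Delta\text{ for }3\le i<q\}.$$
The main weight and the error weight are
$$\begin{aligned}J_x&=N^{-2}\sqrt k\,\alpha_xe^{2k-2\alpha_x}\,1\{\Delta^2\le\alpha_x\le k^{3/4}\},\\ \Upsilon_x&=N^{-2}\sqrt k\,e^{2k-2\alpha_x}\big(\Delta^2\,1\{|\alpha_x|\le\Delta^2\}+n\,1\{\alpha_x>k^{3/4}\}\big).\end{aligned}$$
Sums of these quantities run over $\mathcal D_N$.

**Lemma 4.** *(a) The expected number of high sites is $O(n^2)$. Whp, every high site lies in $\mathcal D_N$ and has $h(x)\le\Delta$.*

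*(b) Whp, $X_i(x)\le2s_i+\Delta$ for all $x\in\mathcal D_N$ and $3\le i<q$.*

*(c) $\sum_xEJ_x=O(k^2)$ and $\sum_xE\Upsilon_x\to0$.*

*Proof.* We repeatedly use $y^2/(2s)\ge2y-2s$.

(a) The Green function of $ND$ is at most $g(n+C)$, and $L(x)$ is geometric given that it is positive. Hence $P(h(x)\ge h)\le Cn^2N^{-2}e^{-2h}$ for $h\ge-H$. Only $O(N^2e^{-k/2})$ sites of $ND$ lie outside $\mathcal D_N$. Part (a) follows.

For the other parts, consider an annulus about $x\in\mathcal D_N$ with radii $Ne^{-s}$ and $Ne^{-s+v}$, both in $[e^k,r_0]$, where $\frac12n^{-4}\le v\le w$. Let $T$ be its number of crossings. By optional stopping of $a(S-x)$, the walk returns from the outer circle to the inner one before reaching $\partial(KN)$ with probability at most
$$1-\frac v{s+C}.\tag{3.1}$$
Including the probability of the first visit gives, for $y>0$,
$$P\big(\sqrt{2vT}\ge y\big)\le\frac{C\log(KN/|x|)}s\exp\Big(-\frac{y^2}{2(s+C)}\Big).\tag{3.2}$$

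(b) Take a maximal $r_in^{-6}$-separated subset of $\mathcal D_N$. It has at most $Cn^{12}e^{2s_i}$ points. Every crossing counted by $T_i(x)$ contains a crossing of a slightly thinner annulus about the nearest net point, of logarithmic width $v_i(1-O(n^{-2}))$. By (3.2), the failure probability at level $i$ is at most $Cn^{12}e^{-2\Delta}$. Sum over $i$.

(c) By (3.2), for every integer $l\le2k$,
$$E\big[e^{2k-2\alpha_x};\ l\le\alpha_x<l+1\big]\le Ck^{-1}\log(KN/|x|)\,e^{-cl^2/k}.$$
Also $N^{-2}\sum_x\log(KN/|x|)=O(1)$. Summation gives the first bound, and
$$\sum_xE\Upsilon_x\le C\Delta^4k^{-1/2}+Cne^{-c\sqrt k}\to0.\qquad∎$$

**Lemma 5.** *Summing over $x\in\mathcal D_N$ and $y\in\mathbb L$ with $e^k\le|y-x|\le3r_0$,*
$$\sum_{x,y}P(E_x^-,\ y\text{ is high})\to0.$$

*Proof.* Assign to each pair a level $4\le i<q$ with $w\le|\log(|y-x|/r_i)|\le6w$. At most $e^{4n-2s_i+Cw}$ pairs receive level $i$.

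Run the walk forever. Let $\zeta_0=0$, and let $\zeta_1<\zeta_2<\cdots$ be its successive arrivals at $\partial_i$ from $\partial_{i-1}$. Let $V_l$ count the visits to $\{x,y\}$ during the cycle $[\zeta_l,\zeta_{l+1})$.

The bounded function $b=a(\cdot-y)-a(\cdot-x)$ satisfies $(P-I)b=\delta_y-\delta_x$. Up to the end of a cycle, the expected number of visits to $y$ minus that to $x$ therefore equals the expected increment of $b$. On $\partial_i$, the function $b$ is $O(w)$ and oscillates by $O(e^{-w})$. Also $b(x)=-b(y)=g(n-s_i)+O(w)$. This gives two estimates.

- For $l\ge1$, given the past at $\zeta_l$, the cycle makes on average $gw+O(e^{-k})$ visits to $x$. So $V_l$ has conditional mean at most $2gw+Ce^{-w}$.
- From a visit to $x$, the rest of the cycle makes on average $g(n-s_i)+O(w)$ visits to $x$, and hence $O(w)$ visits to $y$. From a visit to $y$, it makes $O(w)$ visits to $x$, and hence at most $g(n-s_i)+O(w)$ visits to $y$. In both cases the total is at most $gt'$, where $t'=n-s_i+Cw$.

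Put $s'=s_i+C$ as in (3.1), and $\theta=1/(g(s'+t'))$. The strong Markov property gives $E\binom{V_l}j\le(EV_l)(gt')^{j-1}$, also conditionally on the past at $\zeta_l$. Hence, for $l\ge1$,
$$E\big[(1+\theta)^{V_l}-1\mid\text{past}\big]\le\frac{2w+Ce^{-w}}{s'}.$$
Similarly $E(1+\theta)^{V_0}\le n$.

Together with (3.1), this shows that on $\{\zeta_l<\tau_N\}$, for $l\ge1$,
$$E\big[(1+\theta)^{V_l};\ \zeta_{l+1}<\tau_N\mid\text{past}\big]\le1+\frac{w+Ce^{-w}}{s'}.$$
For $1\le T\le(2s_i-\Delta)^2/(2w)$ it follows that
$$E\big[(1+\theta)^{L(x)+L(y)};\ T_i(x)=T\big]\le Cn\,e^{Tw/s'}\le Cn\,e^{2s_i-\Delta}.$$
If both sites are high, then $(1+\theta)^{L(x)+L(y)}\ge e^{4n-Cw}$. Summing over $T$, the pairs and the levels gives a total of at most $e^{-\Delta+Cw}\to0$. ∎

## 4. The neighbourhood of a high site

Fix $x\in\mathcal D_N$ and $r\ge e^{k+2w}$. An *$r$-excursion* is a walk started on $\partial(re^{-w})$ and stopped on $\partial(r)$. Its *trace* is the possibly empty sequence of its positions in the core $\mathcal C=\{z:|z-x|<re^{-2w}+R\}$.

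**Lemma 6.** *There is a law $\vartheta_r$ on traces such that, conditionally on the endpoints of an $r$-excursion, every trace has probability $1+O(e^{-cw})$ times its $\vartheta_r$-probability.*

*Proof.* Write $\simeq$ for equality up to such a factor. Let $\mathsf H$ be the exit law on $\partial(r)$ from $x$, and $\mathrm{hm}$ the harmonic measure of $\mathcal C$.

From $y\in\partial(re^{-w})$, the walk reaches $\mathcal C$ before $\partial(r)$ with probability $\simeq\frac12$. Subtract from each unrestricted hitting law the contribution of paths that visit the other set first. By (P),
$$P_y(\text{enter }\mathcal C\text{ at }z,\text{ before }\partial(r))\simeq\tfrac12\mathrm{hm}(z),\qquad P_y(\text{reach }\partial(r)\text{ at }z',\text{ before }\mathcal C)\simeq\tfrac12\mathsf H(z').$$
The second formula handles the empty trace.

For a nonempty trace and exit point $z'$, the joint probability is a product of three terms. The first is the entrance probability above. The second depends only on the trace. The third is the probability of going from the last point of the trace to $z'$ without returning to $\mathcal C$. Decomposing at $\partial(re^{-w})$ shows that this is $\simeq\mathsf H(z')$ times a function of that last point.

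Now divide by $P_y(\text{exit at }z')\simeq\mathsf H(z')$. Take $\vartheta_r$ to be the conditional law for one fixed pair of endpoints. ∎

For the rest of this section take $r=r_{q-1}$, so that $\mathcal C\supset x+B_k$. Let $P^{(u)}$ be the law of the loop formed by $u$ independent excursions of the unkilled walk from $x$ to $x$. Under this law, $L$ is the local time of the loop, so $L(x)=u$, and $T$ is its number of crossings from $\partial_q$ to $\partial_{q-1}$.

**Lemma 7.** *Let $\Psi\ge0$ be a function of $L|_{\mathcal C}$. Uniformly in $\Psi$, $u\ge1$ and $1\le l\le n^{10}$,*
$$\vartheta_r^{\otimes l}\big[\Psi;\ L(x)=u\big]=(1+o(1))\,\frac lu\,E^{(u)}[\Psi;\ T=l].$$

*Proof.* A loop with $T=l$ has, cyclically, $l$ arrivals at $\partial_q$ from $\partial_{q-1}$. Its weight, the product of its step probabilities, is invariant under re-rooting. Count in two ways the loops with one marked arrival and one marked visit to $x$:
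$$l\,E^{(u)}[\Psi;T=l]=u\sum_{y\in\partial_q}E_y\big[\Psi;\ L(x)=u,\ \text{the }(l+1)\text{-st }r\text{-excursion starts at }y\big].$$
On the right, $L$ is accumulated during the first $l$ of the $r$-excursions.

Given the path to the end of the $l$-th one, the last condition has probability $1+o(1)$ times the harmonic measure of $y$, by (P). These harmonic measures sum to one. Lemma 6, applied $l$ times, finishes the proof. ∎

Fix a continuous, compactly supported $f:\mathbb R^2\times(-\infty,\infty]\to[0,\infty)$ that vanishes at heights at most $-H$. Put
$$\Phi_x=1-\exp\Big(-\sum_{z\in B_k}f\big(\tfrac{x+z}N,h(x+z)\big)\Big),\qquad\bar\Phi(y,h)=\int\Big(1-e^{-\sum_zf(y,h+\omega_z)}\Big)\bar\nu(d\omega).$$
We also allow the choice $\Phi_x\equiv1$, $\bar\Phi\equiv\Xi$.

Call $u$ *admissible* if $m:=\sqrt{2u/g}$ equals $m_N+h$ with $h\in[-H,\Delta]$. Under $P^{(u)}$, attach to each of the $T$ crossings an independent exponential variable of mean $2w$. Let $Y_*^2$ be their sum, with $Y_*\ge0$. Define
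$$\beta=2s_*-Y_*,\qquad\gamma_*=2(n-s_*)+c_0,\qquad\mathcal R=\{|Y_*-m|\le k^3\},$$
and the measure
$$Q_u=\sqrt{Y_*/m}\;e^{2(m-Y_*)-\gamma_*}\cdot P^{(u)}.$$
Heights, $\Phi_x$ and the event "peak" refer here to the local time of the loop.

**Lemma 8.** *Uniformly over admissible $u$,*
$$Q_u(1)=O(1),\quad Q_u(\mathcal R^c)=O(e^{-k}),\quad Q_u(\mathrm{peak})=o(1/\Delta),\quad Q_u(\beta^+;\mathrm{peak},\mathcal R)=O(1).$$
*Uniformly for bounded $h$,*
$$Q_u(\beta^+\Phi_x;\ \mathrm{peak},\ \mathcal R)=\bar\Phi(x/N,h)+o(1).$$

*Proof.* **Moments of one excursion.** Let $\ell(z)$ count its visits to $x+z$, for $z\in B_k\setminus\{0\}$. Let $\Lambda$ be its contribution to $Y_*^2$.

Up to $O(e^{-k})$, the value of $a(\cdot-x)$ on $\partial_{q-1}$ is $a_*=(g\gamma_*+1)/2\asymp k$. By optional stopping, the probability of reaching $\partial_{q-1}$ before the next visit to $x$ is $1/a_*$ from $x$, is $a(z)/a_*$ from $x+z$, and is $1-gw/a_*$ from $\partial_q$. The relative errors are $O(e^{-k})$.

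Thus $\ell(z)$ and $\Lambda$ have subexponential norms $O(k)$. Summing geometric series gives, with errors $O(e^{-w})$,
$$E\Lambda=2/g,\qquad\operatorname{Var}\Lambda=4\gamma_*/g,\qquad\operatorname{Cov}(\Lambda,\ell(z))=2\gamma(z).\tag{4.1}$$
For the last identity, count pairs consisting of a visit to $x+z$ and a crossing. The mean number of crossings after a visit is $a(z)/(gw)$. The mean number of crossings is $1/(gw)$, and each is followed on average by $a(z)+O(e^{-2w})$ visits, by the formula for $G_0$. Hence $E\Lambda\ell(z)=4a(z)/g+O(e^{-w})$.

**Tilting.** Bernstein's inequality gives $P^{(u)}(|Y_*-m|>s)\le Ce^{-cs^2/k^2}$. Integrating this bound gives $Q_u(\mathcal R^c)=O(e^{-k})$.

Let $\tilde P$ be the probability law obtained by weighting each excursion by $e^{-\Lambda/m}$. The excursions remain i.i.d. By (4.1),
$$E^{(u)}e^{-Y_*^2/m}=e^{-m+\gamma_*+o(1)}.$$
Since $2(m-Y_*)=m-Y_*^2/m+(Y_*-m)^2/m$, we have $Q_u=(1+o(1))\tilde P$ on $\mathcal R$. In particular $Q_u(1)=O(1)$.

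**Gaussian approximation.** Put
$$\hat\omega_z=\frac{L(x+z)-u}{gm},\qquad\Theta=\frac{Y_*^2-m^2}{2m}+\gamma_*.$$
Tilting changes the mean of a one-excursion coordinate $\xi$ by $-\operatorname{Cov}(\xi,\Lambda)/m+O(k^3/m^2)$. It changes covariances by $O(k^3/m)$.

Recall that $u=gm^2/2$. By (2.1) and (4.1), the following hold under $\tilde P$, with errors $O(k^3/n)$:

- $\hat\omega$ has the mean and covariance of $\omega$;
- $\tilde E\Theta=0$, $\operatorname{Var}\Theta=\gamma_*/2$ and $\operatorname{Cov}(\Theta,\hat\omega_z)=\gamma(z)/2$.

By (2.2), these are the moments of $(\omega,-M_k-\mathcal N)$. Here $\mathcal N$ is an independent centred Gaussian of variance $\gamma_*/2-\operatorname{Var}M_k\asymp w$.

Apply (C) with $d\le Ce^{2k}$, $B=O(k)$ and $u\asymp n^2$. The joint distribution functions of $(\hat\omega,\Theta)$ and $(\omega|_{B_k},-M_k-\mathcal N)$ differ by $O(n^{-1/3})$. The Gaussian marginals are continuous, so the same holds if some inequalities are strict.

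The peak event requires $\hat\omega_z\le0$ or $\hat\omega_z<0$ for each $z\neq0$. Hence $\tilde P(\mathrm{peak})=P(A_k)+O(n^{-1/3})$, which is $o(1/\Delta)$ by Lemma 3(a). Also $\tilde P(\mathcal R^c)=O(n^{-1/3})$.

On $\mathcal R$ we have $\beta=-\Theta+O(\Delta)$ and $|\Theta|\le2k^3$. Write $\Theta^-=\int_0^{2k^3}1\{\Theta<-s\}\,ds$ there, and apply the Gaussian approximation inside the integral. The shifts $O(\Delta)$ and $\mathcal N$ cost $O(\Delta P(A_k))+o(1)=o(1)$. Thus, uniformly in $(y_z)$,
$$Q_u\big(\beta^+;\mathrm{peak},\mathcal R,\ \hat\omega\le y\text{ on }B_k\big)=E\big[M_k^+;A_k,\ \omega\le y\text{ on }B_k\big]+o(1).\tag{4.2}$$

By Lemma 3(b), the measure on the left has bounded mass, and its finite-dimensional marginals converge weakly to those of $\bar\nu$. Finally,
$$h(x+z)-h=\sqrt{m^2+2m\hat\omega_z}-m.$$
This is at most $\hat\omega_z$, and equals $\hat\omega_z+o(1)$ for bounded $\hat\omega_z$. By (4.2) and Lemma 3(c), the sum defining $\Phi_x$ can be restricted to a fixed ball with arbitrarily small error. Weak convergence then gives the last assertion. ∎

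## 5. The conditional one-point estimate

For $x\in\mathcal D_N$, take all excursions from $\partial_1$ to $\partial_0$ before $\tau_N$. Delete their interiors and durations, but keep their endpoints, marked as such. Let $\mathcal F_x$ be generated by the remaining infinite path.

Given $\mathcal F_x$, the $T_1(x)$ deleted pieces are independent $r_0$-excursions conditioned on their endpoints. Define the bounded continuous function
$$\phi(y)=\sqrt{2/\pi}\,e^{c_0}\int_{-H}^\infty e^{-2h}\,\bar\Phi(y,h)\,dh.$$

**Proposition 9.** *There are variables $K_x\ge0$ with $\sum_xEK_x\to0$ such that, for either sign,*
$$\Big|E\big[\Phi_x1_{E_x^\pm}-\phi(x/N)J_x\ \big|\ \mathcal F_x\big]\Big|\le o(1)\,E[J_x\mid\mathcal F_x]+K_x.$$

*Proof.* We prove this with
$$K_x=C\,E[\Upsilon_x\mid\mathcal F_x]+C\,1\{T_1(x)>n^3\}+Ce^{-cn^2}.$$
The sum of the expectations tends to zero by Lemma 4(c) and (3.2). Assume from now on that $T_1\le n^3$, and drop $x$ from the notation.

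**Step 1: a branching process.** The variables $\Phi1_{E^\pm}$, $J$ and $\Upsilon$ are $[0,1]$-valued functions of the traces of the $r_0$-excursions. By Lemma 6, removing the conditioning on exit points changes their expectations by a factor $1+o(1)$. So consider $T_1$ independent unconditioned excursions.

Record the successive distinct circles that they visit. By optional stopping, from $\partial_i$ with $1\le i<q$, the next circle is $\partial_{i+1}$ or $\partial_{i-1}$ with probabilities
$$\frac{v_i}{v_i+v_{i+1}}\quad\text{and}\quad\frac{v_{i+1}}{v_i+v_{i+1}}.$$
Whatever the past, the relative errors are $O(n^4e^{-k})$.

Let $\mathbf P$ be the law of the counts for the chain with exactly these probabilities. Under $\mathbf P$, given $T_1,\dots,T_i$, the count $T_{i+1}$ is a sum of $T_i$ independent geometric variables on $\{0,1,\dots\}$ of mean $v_i/v_{i+1}$.

In either model, one excursion makes more than $l$ crossings at a given level with probability at most $e^{-cl/n^5}$. So all counts are at most $n^{10}$ outside probability $O(e^{-cn^2})$, and this bound survives multiplication by $T_q$. When all counts are at most $n^{10}$, the two laws agree up to a factor $1+o(1)$.

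Next, condition on everything outside the excursions from $\partial_q$ to $\partial_{q-1}$, and apply Lemmas 6 and 7. Put
$$\pi_u(l)=E^{(u)}[\Phi;\ \mathrm{peak},\ T=l],\qquad I^\pm=1\{X_i\le2s_i\pm\Delta,\ 3\le i<q\}\sum_u\frac{T_q}u\,\pi_u(T_q),$$
where $u$ runs over admissible values. We obtain
$$E[\Phi1_{E^\pm}\mid\mathcal F_x]=(1+o(1))\,\mathbf EI^\pm+O(e^{-cn^2}).$$
The same relation holds between $E[J\mid\mathcal F_x]$ and $\mathbf EJ$, and between $E[\Upsilon\mid\mathcal F_x]$ and $\mathbf E\Upsilon$. It therefore suffices to prove
$$\mathbf EI^\pm=(\phi(x/N)+o(1))\,\mathbf EJ+O(\mathbf E\Upsilon)+O(e^{-cn^2}).\tag{5.1}$$

**Step 2: Bessel representation.** Realise $\mathbf P$ by alternately sampling
$$Y(s_i)^2\sim2v_i\,\mathrm{Gamma}(T_i),\qquad T_{i+1}\sim\mathrm{Poisson}\big(Y(s_i)^2/(2v_{i+1})\big).$$
Then $(Y(s_i))$ is a zero-dimensional Bessel process observed at the times $s_i$.

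Condition on $T_3$ and on $y_0=Y(s_3)$. Since $v_3=n^{-4}$, we may assume $|y_0-X_3|\le1/n$, at a cost $O(e^{-cn^2})$. Thus $y_0=2s_3-\alpha+O(1/n)$. We may also assume $0<X_3\le2s_3\pm\Delta$, since otherwise $I^\pm=J=0$. In particular $\alpha\ge-\Delta-1$.

Let $\rho^\pm$ be the density of $Y(s_*)$ on $(0,\infty)$, restricted to the event
$$\mathcal B^\pm=\{X_i\le2s_i\pm\Delta\text{ for }4\le i<q\}.$$
For $\lambda=y^2/(2w)$, the quantity $l\,e^{-\lambda}\lambda^l/l!$ is $\lambda$ times the $\mathrm{Gamma}(l)$ density at $\lambda$. Changing variables gives the exact identity
$$\mathbf E[I^\pm\mid T_3,y_0]=\sum_u\frac1{2u}E^{(u)}\big[Y_*\rho^\pm(Y_*)\,\Phi;\ \mathrm{peak}\big],\tag{5.2}$$
where the integrand is zero if $Y_*=0$.

Put $t_*=s_*-s_3\sim n$. On paths avoiding zero, the Bessel law has density
$$\Big(\frac{y_0}{Y(s_*)}\Big)^{1/2}\exp\Big(-\frac38\int_{s_3}^{s_*}Y(s)^{-2}ds\Big)$$
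with respect to Wiener measure. Consequently
$$\rho^\pm(y)=\sqrt{\frac{y_0}{2\pi t_*y}}\;e^{2t_*+2y_0-2y}\,\chi^\pm(y),\tag{5.3}$$
where
$$\chi^\pm(y)=e^{-(y-y_0-2t_*)^2/(2t_*)}\;\mathbb E\Big[1_{\{\min Y>0\}}\,e^{-\frac38\int Y^{-2}}\,\mathbf P\big(\mathcal B^\pm\mid(Y(s_i))_i\big)\Big]\le1.$$
Here $\mathbb E$ refers to a Brownian bridge $Y$ from $y_0$ to $y$ on $[s_3,s_*]$.

**Step 3: the ballot estimate.** Put $\beta=2s_*-y$. We claim that, for $|\alpha|\le k^{3/4}$ and $|\beta|\le2k^3$,
$$(1-o(1))(\alpha-3\Delta)^+(\beta-3\Delta)^+\le\frac n2\chi^\pm(y)\le(1+o(1))(\alpha^++3\Delta)(\beta^++3\Delta).\tag{5.4}$$

The process $2s-Y(s)$ is a Brownian bridge from $\alpha+O(1/n)$ to $\beta$. Outside probability $O(n^{-10})$, we have $Y(s)\ge s$ throughout, and $Y$ oscillates by at most $\Delta/4$ on every $[s_{i-1},s_i]$. This uses $\Delta^2/w=(\log n)^4$. On this event both exponential factors in $\chi^\pm$ are $1+o(1)$.

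Given $(Y(s_i))_i$, the probability that $T_i=l$ is proportional to $\mathrm{Poi}_z(l)\,\mathrm{Poi}_z(l-1)$. Here $\mathrm{Poi}_z$ is the Poisson mass function and $z=Y(s_{i-1})Y(s_i)/(2w)\ge1$. The normalising sum and $\max_l\mathrm{Poi}_z(l)$ are both of order $z^{-1/2}$. So this probability is at most $C\,\mathrm{Poi}_z(l)$.

Hence, outside conditional probability $O(n^{-10})$, every $X_i$ is within $\Delta/2$ of $Y(s_i)$. Up to these exceptional events,
$$\{2s-Y(s)\ge2\Delta\text{ for all }s\}\subset\mathcal B^\pm\subset\{2s-Y(s)\ge-2\Delta\text{ for all }s\}.$$
A Brownian bridge of length $t_*$ between $b_1,b_2>0$ stays positive with probability $1-e^{-2b_1b_2/t_*}$. This proves (5.4). Replacing $2\Delta$ by $3\Delta$ absorbs the additive errors.

**Step 4: summation.** By the definitions of $m$ and $\gamma_*$,
$$2t_*+2y_0-2m+\gamma_*=2k-2\alpha-2n+2\log n-2h+c_0+o(1).$$
Also $2u=gm^2$ and $m\sim2n$. Substituting (5.3) into (5.2) gives
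$$\mathbf E[I^\pm\mid T_3,y_0]=(1+o(1))\,N^{-2}\sqrt{\frac{y_0}\pi}\;e^{c_0+2k-2\alpha}\sum_u\frac{e^{-2h}}{gm}\,Q_u\Big(\frac n2\chi^\pm(Y_*)\,\Phi;\ \mathrm{peak}\Big).$$
Consecutive admissible values of $h$ are $(1+o(1))/(gm)$ apart, so this is a Riemann sum. By Lemma 8, the event $\mathcal R^c$ contributes $o(1)$ to it. On $\mathcal R$ we have $|\beta|\le2k^3$. There are three cases.

- If $\Delta^2\le\alpha\le k^{3/4}$, then $y_0\sim2k$, and (5.4) gives $\frac n2\chi^\pm=(1+o(1))\,\alpha\,(\beta^++O(\Delta))$. Lemma 8 and dominated convergence give the value $(\phi(x/N)+o(1))J$.
- If $-\Delta-1\le\alpha<\Delta^2$, then (5.4) and Lemma 8 give $O(\Upsilon)$.
- If $\alpha>k^{3/4}$, then $\chi^\pm\le1$ and $Q_u(1)=O(1)$ give $O(\Upsilon)$.

This proves (5.1). ∎

## 6. Identification of the intensity

**Lemma 10.** *For every continuous $\varphi$ on $\mathbb R^2$,*
$$\Big(S^N,\ \sum_x\varphi(x/N)J_x\Big)\Longrightarrow\Big(W,\ \frac1{\pi g}\int\varphi\,d\mu^D\Big).$$

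*Proof.* Couple the walk and $W$ so that $\sup_{t\le n^2}|S^N_t-W_t|\le N^{-1/3}$ outside probability $O(N^{-1})$.

Consider the time interval from when $W$ first comes within $2N^{-1/3}$ of $D^c$ until it first reaches distance $2N^{-1/3}$ from $D$. Outside probability $O(N^{-c})$, this interval lies in $[0,n^2]$ and contains both $\tau$ and $\tau_N/N^2$. By convexity and gambler's ruin, $W$ moves less than $N^{-1/6}$ during it, again outside probability $O(N^{-c})$. So the difference between the exit times does not affect crossings about sites of $\mathcal D_N$.

Put $\varepsilon=e^{-k}$ and $U(y)=U_\varepsilon^\tau(y)$. Let $x(y)$ be the site nearest to $Ny$, and $D'=\{y:x(y)\in\mathcal D_N\}$. We claim that
$$P\big(|X_3(x(y))-U(y)|>2/n\big)\le CN^{-c}\qquad(y\in D').\tag{6.1}$$

Let $T'$ count the Brownian crossings of the annulus about $y$ with radii $\varepsilon e^{-v_3}$ and $\varepsilon$. Thicken or thin this annulus by $2N^{-1/3}$ at both boundaries. On the coupling event, both $T'$ and $T_3(x(y))$ lie between the Brownian crossing counts of these two annuli.

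The thinned annulus has $O(n^5)$ crossings on average. At each end of such a crossing, $W$ reaches the corresponding boundary of the thickened annulus before crossing again, except with conditional probability $O(N^{-1/3}e^kn^4)$. Hence $T'=T_3(x(y))$ outside probability $O(N^{-c})$.

By excursion theory, $T'=\mathsf N(U(y)^2/(2v_3))$ for a unit Poisson process $\mathsf N$. Also $U(y)^2$ is stochastically dominated by an exponential variable of mean $2(k+\log K)$. Outside probability $O(e^{-cn^2})$, the argument of $\mathsf N$ is at most $n^{10}$ and $\sup_{s\le n^{10}}|\sqrt{\mathsf N(s)}-\sqrt s|\le n$. Multiplying by $\sqrt{2v_3}$ proves (6.1).

The density of $\mu_\varepsilon$ is
$$j(y)=\sqrt k\,\alpha'e^{2k-2\alpha'},\qquad\alpha'=2k-U(y).$$
The exponential domination gives $E|j(y)|\le Ck^2$ and $Ej(y)^2\le e^{Ck}$ for all $y\in D$. The set $D\setminus D'$ has area $O(e^{-k/2})$, so its contribution vanishes in $L^1$. By Cauchy–Schwarz, so does the contribution of the exceptional events in (6.1), both to $j$ and to $N^2J_{x(y)}$.

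For the remaining $y$, on the event of Lemma 4(b),
$$|j(y)-N^2J_{x(y)}|\le o(1)\,N^2J_{x(y)}+CN^2\Upsilon_{x(y)}.$$
Each rescaled lattice cell has area $\pi g/N^2$. Integrate, and use Lemma 4(c) and (J). The test function $1$ shows that $\sum_xJ_x$ is tight. The test function $\varphi$ then gives the lemma. ∎

## 7. Proof of Theorem 2(a)

Write $J=\sum_xJ_x$, which is tight. Write $x\sim y$ if $|x-y|\le3r_0$. When $y\not\sim x$, the variables $J_y$ and $\Phi_y1_{E_y^\pm}$ are $\mathcal F_x$-measurable. The cutoff $\alpha_y\ge\Delta^2$ gives the deterministic bound
$$\sum_{y\sim x}J_y\le Ck^{3/2}e^{4w-2\Delta^2}\le e^{-\Delta}.\tag{7.1}$$

**Reduction to peaks.** Put $J^x=\sum_{y\not\sim x}J_y$. Proposition 9 with $\Phi\equiv1$, and (7.1), give
$$E\Big[e^{-J}\sum_x1_{E_x^+\setminus E_x^-}\Big]\le\sum_xE\big[e^{-J^x}(1_{E_x^+}-1_{E_x^-})\big]\le o(1)\,E[Je^{-J}]+o(1)\to0.$$
Since $J$ is tight, whp no event $E_x^+\setminus E_x^-$ occurs. By Lemmas 4 and 5, whp every high peak $x$ satisfies $E_x^-$ and has no high site at distance in $[e^k,3r_0]$.

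On this event every high site lies in $x+B_k$ for exactly one high peak $x$. Indeed, start at a high site and move repeatedly to the top site within distance less than $e^k$. This ends at a high peak $x$, and the gap around $x$ forces the whole chain to lie in $x+B_k$. The same gap gives uniqueness.

Thus, with $\Phi_x$ defined from $f$ and $I_x=\Phi_x1_{E_x^-}$,
$$e^{-\eta_N^{\tau_N}(f)}=\prod_x(1-I_x)\quad\text{whp}.\tag{7.2}$$
Lemmas 4 and 5 and (7.1) also give
$$\sum_{x\sim y}E\big[J_xJ_y+I_xJ_y+I_xI_y1_{x\ne y}\big]\to0.\tag{7.3}$$

**Poisson approximation.** Let $F$ be a bounded Lipschitz function of $S^N$ on a bounded time interval, for the uniform norm. Let $F_x$ be the same function of the shortened path that generates $\mathcal F_x$.

By Lemma 4(a), whp the deleted time is at most $Cr_0^2n^2=o(N^2)$ for all $x$ simultaneously. Hence $\max_x|F-F_x|\to0$ in probability.

Fix $\epsilon\in(0,1)$ and write $\phi_x=\phi(x/N)$. For $\lambda\in[0,1]$ define
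$$\Pi(\lambda)=\prod_y(1-\lambda I_y)\,e^{-(1-\lambda)\phi_yJ_y-\epsilon J_y}.$$
Let $\Pi^{-x}$ omit the single factor $1-\lambda I_x$. Let $\Pi_x$ omit all factors with $y\sim x$, so that $\Pi_x$ is $\mathcal F_x$-measurable. Then
$$\Pi(1)-\Pi(0)=\int_0^1\sum_x\big(\phi_xJ_x\Pi-I_x\Pi^{-x}\big)\,d\lambda.$$
The sum of the absolute values of these terms has integral at most $C/\epsilon+1$. Indeed, $Je^{-\epsilon J}\le1/\epsilon$ and $\int_0^1\sum_xI_x\prod_{y\ne x}(1-\lambda I_y)\,d\lambda\le1$.

After multiplying by $F$, we may therefore replace $F$ by $F_x$ in the $x$-th term, with total error $o(1)$ in $L^1$. By (7.3), we may next replace both $\Pi$ and $\Pi^{-x}$ by $\Pi_x$. Hence
$$E\big[F\,(\Pi(1)-\Pi(0))\big]=\int_0^1\sum_xE\big[F_x\Pi_x\,(\phi_xJ_x-I_x)\big]\,d\lambda+o(1).$$
By (7.1), $\Pi_x\le2e^{-\epsilon J}$. Proposition 9 bounds the right side in absolute value by $o(1)E[Je^{-\epsilon J}]+o(1)$, which tends to zero.

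Now let $\epsilon\downarrow0$, using tightness of $J$. With (7.2) and Lemma 10 we obtain
$$E\Big[F(S^N)\,e^{-\eta_N^{\tau_N}(f)}\Big]\longrightarrow E\Big[F(W)\exp\Big(-\frac1{\pi g}\int\phi\,d\mu^D\Big)\Big].$$
By (2.5), the exponential on the right is the conditional Laplace functional of $\mathcal P(\mu^D)$. Since $F$, $H$ and $f$ were arbitrary, this proves (a). ∎

## 8. Fixed times

*Construction of $\mu_1$ and proof of Theorem 2(b).* Take $D$ to be a large disc. Work on $\{\tau>1\}$ for Brownian motion and on $\{\tau_N>N^2\}$ for the walk. These events have probability as close to one as we wish. Put $\mathcal K=W[1,\tau]$.

Consider two families of measures on $D$: the measures $\mathfrak m_\varepsilon^1$, and the counting measures of the points $x/N$ with $\sqrt{2L_{N^2}(x)/g}\ge m_N-H$. Each is determined by the rescaled path up to time $1$. Each is eventually dominated by its counterpart at the exit time.

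By (J) and part (a), their total masses are tight. Since $\mu^D$ has no atoms, their mass within distance $\delta'$ of the position at time $1$ tends to zero in probability. Here we first let $\varepsilon\to0$ or $N\to\infty$, and then $\delta'\to0$.

Any other point of $D$ is approached within distance $\delta$ by the remaining path, before it exits $D$, with conditional probability at most
$$C\,\frac{\log(K/\delta')}{\log(K/\delta)}.$$
So the mass of the $\delta$-neighbourhood of the remaining path tends to zero in probability, when $\delta\to0$ after $\varepsilon\to0$ or $N\to\infty$.

Outside this neighbourhood, the local times at time $1$ equal those at the exit time. Using continuous cutoffs in the distance to the remaining path, we conclude that
$$\mathfrak m_\varepsilon^1\to\mu^D|_{\mathcal K^c}\ \text{ in probability},\qquad(S^N,\eta_N^{N^2})\Rightarrow\big(W,\mathcal P(\mu^D|_{\mathcal K^c})\big)$$
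on the events under consideration.

Letting $D$ increase to $\mathbb R^2$ constructs the finite measure $\mu_1$ and proves (b). Almost surely $W$ exits some small disc $D_0$ of rational radius before time $1$. Then $\mu_1\ge\mu^{D_0}$, so $Z>0$. ∎

*Proof of Theorem 1.* Take $N=\sqrt t$. Given $W$, the highest Poisson point $(x^*,h^*)$ of $\mathcal P(\mu_1)$ is unique, and its two coordinates are independent. The location $x^*$ has law $\mu_1/Z$, and
$$P(h^*\le s\mid W)=\exp\big(-\tfrac12\kappa Ze^{-2s}\big).$$
Clusters sit at a single location and have maximum $0$. Theorem 2(b) therefore gives
$$\big(x_t^*/N,\ \sqrt{2L_t^*/g}-m_N\big)\Rightarrow(x^*,h^*),$$
jointly with the path. Squaring,
$$\frac{2L_t^*}{g\log t}-\log t+2\log\log t\Longrightarrow2h^*+2\log2.$$
The conditional distribution function of the limit is $\exp(-2\kappa Ze^{-s})$, which is that of $G+\log(2\kappa Z)$. ∎
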